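\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsthm,mathtools,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{deff}[theo]{Definition}
\newtheorem{ex}[theo]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Y}{\widetilde{Y}}
\newcommand{\sz}{\mathsf{s}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\RInd}{RInd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}

\title[Growth of tilting modules for $\SL_3$]{The growth of tilting modules for $\SL_3$ and of three-row decomposition numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

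\begin{document}

\begin{abstract}
We determine the order of growth of the indecomposable tilting modules for $\SL_3$ in every characteristic $p>0$: the largest dimension among those with highest weight of size $n$ is $\exp(\Theta((\log n)^2))$. The same holds for the decomposition numbers and composition lengths of Specht modules with at most three rows, which are the cell modules for the $\SL_3$ analogue of the Temperley--Lieb algebra. For fixed $p$, the exponential growth suggested by the billiards conjecture of Lusztig and Williamson therefore does not occur. On the other hand, the growth is too fast for digit formulas of the kind that govern the Temperley--Lieb algebra.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The cell modules of the Temperley--Lieb algebra $\mathsf{TL}_n(2)$ are the Specht modules of the symmetric group $\mathfrak S_n$ with at most two rows. In characteristic $p$ their decomposition numbers are $0$ or $1$ and can be read from $p$-adic digits \cite{James}. This description extends to mixed characteristic \cite{Spencer,STWZ}, and Martin, Sen\'ecal and Spencer \cite{MSS} have recently shown that digits control the entire lattice of submodules. Behind these results lies the complete knowledge of the tilting modules for $\SL_2$.

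The next case is much less understood. Decomposition numbers of Specht modules with three rows are the multiplicities of Weyl modules in the indecomposable tilting modules $T(\lambda)$ for $\SL_3$ \cite{Donkin,Erdmann}. Donkin's tensor product formula reduces their computation to weights $\lambda$ near a wall of the dominant chamber. There the characters have been worked out in an initial range \cite{JGJensen,Parker}, and they are expressed in general by the $p$-canonical basis \cite{RW}. That basis can be computed algorithmically, but it is difficult even to estimate.

On the strength of such computations, Lusztig and Williamson \cite{LW} conjectured that the second generation of these characters is governed by a discrete dynamical system of billiards. They noted a striking consequence: decomposition numbers of symmetric groups would grow exponentially with the weight. The conjecture was later corrected by L.~T.~Jensen \cite{LTJensen}. A basic test case is $\dim T(n\omega_1)$, which is the number of trivial composition factors of the $\mathfrak S_n$-module $(\kk^3)^{\otimes n}$. It lies between a polynomial in $n$ and $3^n$, and to our knowledge it was not known to be either superpolynomial or subexponential.

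This paper shows that it is both. For every prime $p$ there are constants $c,C>0$ such that
\[
n^{c\log n}\leq \dim T(n\omega_1)\leq n^{C\log n}
\]
for large $n$. The lower bound holds for all highest weights of size $n$ near a wall, and the upper bound holds for all highest weights of size at most $n$. Theorem~\ref{main} gives explicit constants. It follows that the largest three-row decomposition number of $\mathfrak S_n$ is $\exp(\Theta((\log n)^2))$. Thus no version of the billiards conjecture that forces exponential growth for fixed $p$ can be correct. It also follows that these dimensions are not given by a product of matrices indexed by digits, as they are for $\SL_2$. We do not obtain the characters themselves, our estimates are not uniform in $p$, and we do not treat quantum groups.

The proof compares weights of size $n$ with weights of size about $n/p$. A tilting module near a wall appears as the last term of the minimal tilting resolution of an explicit induced module. The other terms are controlled, through a periodic complex of modules for the Borel subgroup, by the cohomology of line bundles whose weights are smaller by a constant factor. Passing from one scale to the next multiplies dimensions by at least a linear factor and at most a polynomial one, and there are about $\log n$ scales.

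Several ingredients have earlier sources. Minimal tilting complexes were studied systematically by Gruber \cite{Gruber}. The use of the Steinberg module to split complexes is familiar from \cite{BEO}, and we compute cohomology of the Frobenius kernel by the method of Andersen and Jantzen \cite{AJ}. Our choice of objects was guided by the relation between tilting modules and coherent sheaves on the nilpotent cone \cite{Bez,AH}, although no result from that theory is used. The characters of the line bundle cohomology that appears are studied in \cite{KMRR}. We need instead information about its tilting complexes, which we obtain directly.

Section~\ref{s:tilt} collects estimates on minimal complexes. In Section~\ref{s:walls} we construct the resolutions and the periodic complex. The upper and lower bounds occupy Sections~\ref{s:upper} and~\ref{s:lower}, and Section~\ref{s:cell} states the main theorem and its consequences for cell modules.

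\section{Tilting modules and minimal complexes}\label{s:tilt}

\subsection{Weights and tilting modules}
Let $\kk$ be algebraically closed of characteristic $p>0$, let $G=\SL_3$, and let $B$ be the lower triangular Borel subgroup, with unipotent radical $U$. Modules are rational and finite-dimensional. A subscript $1$ on $G$, $B$ or $U$ denotes the Frobenius kernel, and $M^{[1]}$ is the Frobenius twist. All constants, including those in $O(\cdot)$, depend only on $p$ and on constants chosen earlier. The letter $C$ denotes such a constant and may change from line to line.

We write $(x,y)$ for the weight $x\omega_1+y\omega_2$ and for the corresponding $B$-module. The positive roots are $\alpha_1=(2,-1)$, $\alpha_2=(-1,2)$ and $\theta=(1,1)$. We use two norms,
\[
|(x,y)|=\max(|x|,|y|,|x+y|),\qquad \|(x,y)\|=|x|+|y|.
\]
The first is invariant under the Weyl group. The simple, Weyl, induced and indecomposable tilting modules are $L(\lambda)$, $\Delta(\lambda)$, $\nabla(\lambda)$ and $T(\lambda)$. Put $V=\nabla(1,0)$ and $\St=\nabla((p-1)\theta)$. For a bounded complex $M$ of $B$-modules, let $R(M)=\RInd_B^G M$. The words ``by symmetry'' refer to the automorphism of $G$ that exchanges $x$ and $y$.

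Besides the tensor identity, Kempf vanishing, Serre duality and Steinberg's tensor product theorem, we use the following facts from \cite[II.3, II.6, II.10, II.E]{Jantzen} and \cite[\S1]{Donkin}.
\begin{enumerate}
\item[(T1)] Tilting modules are closed under tensor products, duals and restriction to Levi subgroups. The weight spaces of $T(\lambda)$ with weights in $\lambda-\Z\alpha_i$ form an indecomposable tilting module for the Levi subgroup of $\alpha_i$.
\item[(T2)] The module $\St$ is self-dual and tilting, of dimension $p^3$. It is injective over $G_1$ and free of rank one over $U_1$. One has $\St\otimes\nabla(\nu)^{[1]}=\nabla((p-1)\theta+p\nu)$. If $T$ is tilting, then so are $\St\otimes T^{[1]}$ and $\Hom_{G_1}(\St,T)^{[-1]}$.
\item[(T3)] Represent $(x,y)$ by the triple $(x+y+2,y+1,0)$, up to adding a common integer to the entries. If two weights are linked, then any triples representing them with equal sums agree modulo $p$ up to order. Complexes of $G$-modules decompose according to linkage classes. Every composition factor $L(\nu)$ of $H^*(R(\mu))$ has $\nu$ linked to $\mu$ and $|\nu|\leq|\mu|+2$.
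\end{enumerate}

\begin{deff}
Let $\I$ be the class of direct summands of modules $\St\otimes T$ with $T$ tilting. A dominant weight $(x,y)$ is a \textbf{wall weight} if $\min(x,y)\leq p-2$.
\end{deff}

If $\lambda$ is dominant and not a wall weight, then $T(\lambda)$ is a summand of $\St\otimes T(\lambda-(p-1)\theta)$, so it lies in $\I$. The class $\I$ is closed under duals and under tensoring with $T$ or $T^{[1]}$ for $T$ tilting. For $T^{[1]}$, use (T2) and the fact that $\St$ is a summand of $\St^{\otimes3}$.

\subsection{Minimal complexes}
The bounded derived category of $G$-modules is equivalent to the bounded homotopy category of tilting modules. Each object $X$ is therefore represented by a \textbf{minimal complex} of tilting modules, whose differentials have no invertible component between indecomposable summands. It is unique up to isomorphism, and every tilting complex representing $X$ is its direct sum with a contractible complex (see \cite{Gruber}). Write $\sigma^i(X)$ for its term in degree $i$, so that $\sigma^i(X[n])=\sigma^{i+n}(X)$. We write $M\mid M'$ when $M$ is isomorphic to a direct summand of $M'$.

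\begin{deff}
The \textbf{size} of $X$ is $\sz(X)=\sum_i\dim\sigma^i(X)$. For $h\geq0$, put
\[
N(h)=\max\{\sz(L(\nu)) : |\nu|\leq h\}.
\]
We say that $X$ is \textbf{built from} $X_1,\dots,X_r$ if it is a direct summand of an iterated extension of these objects, each used once.
\end{deff}

Being built from a list is transitive and is preserved by triangulated functors. Taking cones of tilting complexes shows that it implies
\[
\sigma^i(X)\mid \sigma^i(X_1)\oplus\dots\oplus\sigma^i(X_r)\qquad\text{for all }i.
\]
We also have $\sigma^i(T\otimes X)\mid T\otimes\sigma^i(X)$ for $T$ tilting, $\sz(X\otimes X')\leq\sz(X)\sz(X')$, and $\sigma^i(X^*)=\sigma^{-i}(X)^*$. Since $\nabla(\lambda)$ has a finite left resolution by tilting modules, $\sigma^i(\nabla(\lambda))=0$ for $i>0$.

If $\nu$ is maximal among the weights of a minimal complex, then the differentials vanish on the $\nu$-weight spaces, so $\nu$ is a weight of the cohomology. Hence $T(\lambda)$ occurs in the minimal complex of $L(\lambda)$, and
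\begin{equation}\label{TleqN}
\dim T(\lambda)\leq N(|\lambda|).
\end{equation}

\begin{lem}\label{neighbours}
Suppose that $\sigma^i(\St\otimes X)=0$, and let $J\in\I$ be a summand of $\sigma^i(X)$. Then $J\mid\St^{\otimes2}\otimes\sigma^{i+1}(X)$ and $J\mid\St^{\otimes2}\otimes\sigma^{i-1}(X)$.
\end{lem}
\begin{proof}
Let $(M,d)$ be the minimal complex of $X$, let $E=\St^{\otimes 2}$, and let $\varepsilon\colon E\otimes M\to M$ be evaluation. Since $\sigma^i(E\otimes X)=0$, the identity of $E\otimes M^i$ has the form $h(1\otimes d)+(1\otimes d)h$. The evaluation map $E\otimes J\to J$ has a section $s$: for $J=\St\otimes T$ this is the zigzag identity, and it passes to summands. With $\pi\colon M^i\to J$ the projection, we obtain
\[
\mathrm{id}_J=\pi\varepsilon h(1\otimes d)s+\pi d\varepsilon hs.
\]
The second term lies in the radical of the endomorphism algebra of $J$, by minimality. So the first term is invertible, and it factors through $E\otimes M^{i+1}$. The other assertion follows by duality.
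\end{proof}

\subsection{The Levi subgroup}
Let $P\supset B$ be the parabolic subgroup whose Levi factor $H\cong\mathrm{GL}_2$ has root $\alpha_1$. Let $\chi=(0,1)$, a character of $P$, and let $\bar V$ be the $P$-module with weights $(1,0)$ and $(-1,1)$. There are exact sequences of $P$-modules
\begin{equation}\label{euler}
0\to\chi^{-1}\to V\to\bar V\to0,\qquad 0\to\bar V\otimes\chi^{-1}\to V^*\to\chi\to0.
\end{equation}

The centre of $H$ grades every $H$-module, with the weight $(x,y)$ in \textbf{level} $x+2y$. Note that $|x+2y|\leq2|(x,y)|$. Each level is an $\SL_2$-module, and we use the notation $\nabla_H(r)$, $\Delta_H(r)$, $T_H(r)$, $r\geq0$, for such modules. The character of $\nabla_H(r)$ is the quantum number $[r+1]$. Minimal complexes make sense over $H$, and their terms are denoted by $\sigma_H^i$. By (T1),
\begin{equation}\label{restrict}
\sigma_H^i(X|_H)\mid\sigma^i(X)|_H.
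\end{equation}

Call $T_H(r)$ \textbf{small} if $r\leq p-2$. The other indecomposable tilting modules are free over the Frobenius kernel of a root subgroup of $H$. They form a tensor ideal, and their characters are divisible by $[p]$. Modules in $\I$ have no small summands over $H$. The characters $[1],\dots,[p-1]$ are linearly independent modulo $[p]$, so the small summands of a tilting module are determined by its character modulo $[p]$.

\begin{lem}\label{sl2}
The minimal complex of $\Delta_H(r)\otimes\nabla_H(s)$ has no small summands outside degree $\lfloor r/p\rfloor-\lfloor s/p\rfloor$. It has one in that degree if $p\nmid(r+1)(s+1)$.
\end{lem}
\begin{proof}
First let $r=0$ and use induction on $s$. The sequence
\[
0\to\nabla_H(s-2)\to\bar V\otimes\nabla_H(s-1)\to\nabla_H(s)\to0
\]
splits by linkage when $p\nmid s$, which gives the inductive step in that case. If $s=pk$, then $\nabla_H(s-1)=\nabla_H(p-1)\otimes\nabla_H(k-1)^{[1]}$ has no small summands in its minimal complex. So those of $\nabla_H(s)$ come from $\nabla_H(s-2)[1]$, and they lie in degree $-k$. For general $r$, dualise and take the tensor product of complexes. The last claim holds because summands that are not small have dimension divisible by $p$.
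\end{proof}

\subsection{Line bundles}
The variety $G/B$ is the divisor in $\PP^2\times\PP^2$ cut out by the invariant element $q\in V\otimes V^*$. This gives a triangle
\begin{equation}\label{incidence}
R(x-1,0)\otimes R(0,y-1)\xrightarrow{\ q\ }R(x,0)\otimes R(0,y)\to R(x,y).
\end{equation}
Here $R(0,y)$ is $\Sym^yV^*$ for $y\geq0$, zero for $y=-1,-2$, and $(\Sym^{-y-3}V^*)^*[-2]$ for $y\leq-3$, and similarly for $R(x,0)$. In particular, $\dim H^*(R(\mu))\leq C(1+|\mu|)^4$.

\begin{lem}\label{amplitude}
Let $\mu=(x,y)$ be any weight.
\begin{enumerate}
\item For $m\geq 0$, we have $\sigma^i(\nabla(0,m))=0$ if $i<-2m/3$.
\item We have $\sigma^i(R(\mu))=0$ if $i>\frac23(\max(0,-x)+\max(0,-y))+C$.
\item We have $\sigma^i(\St\otimes R(\mu))=0$ if $|i|>\frac{2}{3p}\|\mu\|+C$.
\item We have $\sz(\St\otimes R(\mu))\leq C(1+|\mu|)^4N((|\mu|+2)/p)$.
\end{enumerate}
\end{lem}
\begin{proof}
Splicing \eqref{euler} gives the Koszul sequence $0\to\chi^{-2}\to V\otimes\chi^{-1}\to V^*\to\chi\to0$. Hence $R(x,y)$ is built from either of the lists
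\begin{gather*}
V^*\otimes R(x,y-1),\quad V\otimes R(x,y-2)[1],\quad R(x,y-3)[2];\\
V\otimes R(x,y+1),\quad V^*\otimes R(x,y+2)[-1],\quad R(x,y+3)[-2],
\end{gather*}
and symmetrically in $x$. Induction with the first list gives (1). Induction with the second gives (2), starting from dominant weights, where $R(\mu)=\nabla(\mu)$.

The Frobenius twist of the Koszul sequence gives the same lists with steps $p,2p,3p$ and with $V^{[1]}$ in place of $V$. The minimal complex of $\St\otimes R(\mu)$ has its terms in $\I$, so it remains a tilting complex after tensoring with $V^{[1]}$ or its dual. Now (3) follows by induction from the finitely many weights with $|x|,|y|<3p$.

For (4), each composition factor of $H^*(R(\mu))$ is $L(\nu_0)\otimes L(\nu)^{[1]}$ with $\nu_0$ restricted and $|\nu|\leq(|\mu|+2)/p$. By (T2), its tensor product with $\St$ has size at most $p^3\sz(L(\nu_0))\sz(L(\nu))$.
\end{proof}

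\section{Tilting modules near the walls}\label{s:walls}

\subsection{A family of resolutions}
Let $Z=\RInd_B^P(p-1,0)$, the Steinberg module of $H$. For $b\in\Z$, set
\[
X_b=R(p-1,b)=\RInd_P^G(Z\otimes\chi^b).
\]
Thus $X_b=\nabla(p-1,b)$ for $b\geq0$. Since $Z^*=Z\otimes\chi^{1-p}$, Serre duality on $G/P=\PP^2$ gives
\begin{equation}\label{Xdual}
X_b^*\cong X_{-b-p-2}[2].
\end{equation}

\begin{prop}\label{resolution}
Let $b=pk+r\geq0$ with $0\leq r\leq p-1$. Then $\sigma^i(X_b)=0$ unless $-k\leq i\leq0$, and $\sigma^i(X_b)\in\I$ for $i\neq-k$. If $r=p-1$, then all the terms lie in $\I$ and they vanish for $i<-2k/3$.
\end{prop}
\begin{proof}
If $r=p-1$, then $X_b=\St\otimes\nabla(0,k)^{[1]}$ and Lemma~\ref{amplitude}(1) applies. Also, $X_0=\Sym^{p-1}V$ is tilting. For the remaining cases we use induction on $b$.

Put $M_b=\RInd_P^G(\bar V\otimes Z\otimes\chi^{b-2})$. The sequences \eqref{euler} give triangles
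\[
X_{b-3}\to V\otimes X_{b-2}\to M_b,\qquad M_b\to V^*\otimes X_{b-1}\to X_b.
\]
The object $M_b$ is an extension of $R(p,b-2)$ and $R(p-2,b-1)$. In (T3), take triples with sum $p+2b-1$. Modulo $p$, they are $\{b,b-1,0\}$ for $M_b$, $\{b-1,b-1,1\}$ for $X_{b-3}$, and $\{b,b,-1\}$ for $X_b$. So the first triangle splits if $b\not\equiv1$, and the second splits if $b\not\equiv0$.

If $1\leq r\leq p-2$, it follows that $X_b\mid V^*\otimes X_{b-1}$. If $r=0$ and $k\geq1$, it follows that $X_b$ is built from $V^*\otimes X_{b-1}$ and $V\otimes X_{b-2}[1]$. Here $b-1=p(k-1)+p-1$ and $b-2=p(k-1)+p-2$. In both cases the inductive hypothesis gives the result.
\end{proof}

\begin{cor}\label{window}
Fix $c\geq0$, and let $b=pk+r$ with $0\leq r\leq p-2$ and $k$ sufficiently large. Then $\sigma^{-k}(X_b)$ has no nonzero summand in $\I$. For $-k\leq i\leq-k+c$, each of $\dim\sigma^i(X_b)$ and $\dim\sigma^{i+1}(X_b)$ is at most $p^6$ times the other.
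\end{cor}
\begin{proof}
By Lemma~\ref{amplitude}(3), $\sigma^i(\St\otimes X_b)=0$ for $i\leq-k+c+1$. Apply Lemma~\ref{neighbours}, recalling that $\sigma^{-k-1}(X_b)=0$ and that the terms above degree $-k$ lie in $\I$. The only inequality this leaves is $\dim\sigma^{-k}(X_b)\leq p^6\dim\sigma^{-k+1}(X_b)$. It holds because the complex is exact in degree $-k$, so its first differential is injective.
\end{proof}

\begin{prop}\label{identify}
For $m$ sufficiently large, $\sigma^{-2m}(X_{2pm})\cong T(pm+p-1,0)$.
\end{prop}
\begin{proof}
Write $b=2pm$, $n=pm+p-1$ and $W=\sigma^{-2m}(X_b)$. By Proposition~\ref{resolution}, the characters of $W|_H$ and $X_b|_H$ agree modulo $[p]$. By the branching rule, $\ch X_b|_H$ is the sum of the characters $[i+j+1]$, for $0\leq i\leq p-1$ and $0\leq j\leq b$, placed in level $3(i-j)+2(b-p+1)$.

Group the terms by $d=j-i$. If $d\leq b-p+1$, their sum is $[p][d+p]$. If $d=b-r$ with $0\leq r\leq p-2$, their sum is $[b+1][r+1]$, in level $-2n+3r$. Since $[b+1]\equiv1$ modulo $[p]$, the small summands of $W|_H$ are exactly
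\[
T_H(r)\text{ in level }-2n+3r,\qquad 0\leq r\leq p-2,
\]
each occurring once. All these levels are negative.

Let $T(x,y)$ be a summand of $W$. By Corollary~\ref{window}, $(x,y)$ is a wall weight. The highest level of $T(x,y)$ is $x+2y\geq0$ and contains $T_H(x)$, so $x\geq p-1$ and therefore $y\leq p-2$. Its lowest level is $-2x-y$ and contains $T_H(y)$, so $x=n-2y$. Finally, $(x,y)$ is linked to $(p-1,b)$. By (T3), this means $\{1-y,1+y,0\}\equiv\{1,1,0\}$ modulo $p$, so $y=0$. There is exactly one small summand in level $-2n$, hence $W=T(n,0)$.
\end{proof}

\begin{ex}
For $p=2$ the conclusion already holds when $m=1$. The minimal resolution of $X_4$ is
\[
0\to T(3,0)\to T(2,2)\to T(1,4)\to\nabla(1,4)\to0,
\]
with dimensions $11$, $48$, $72$ and $35$. The two middle terms lie in $\I$.
\end{ex}

\subsection{Periodicity}
The quotient $U/[U,U]$ has coordinates $t_1,t_2$ of weights $\alpha_1,\alpha_2$. Let $A_i$ be the $B$-module of polynomials in $t_i$ of degree less than $p$, and put $A=A_1\otimes A_2$. Differentiation gives exact sequences
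\begin{equation}\label{simpleperiod}
0\to\kk\to A_i\to A_i\otimes\alpha_i\to p\alpha_i\to0.
\end{equation}
We have $Z|_B=A_1\otimes(1-p,p-1)$. Symmetrically, $Z'=A_2\otimes(p-1,1-p)$ is the Steinberg module of the other Levi subgroup, so $A=Z\otimes Z'$. Let $S=\St\otimes(p-1)\theta$, a $B$-module with lowest weight $0$, and let $f\in\operatorname{Lie}U$ be a root vector of weight $-\theta$.

\begin{lem}\label{thetaperiod}
The map $f\colon S\to S\otimes\theta$ is a $B$-homomorphism with kernel $A$. The map $f^{p-1}$ identifies its cokernel with $A\otimes p\theta\subset S\otimes p\theta$.
\end{lem}
\begin{proof}
The element $f$ is fixed by $U$, so the map is $B$-linear. As $S$ is free of rank one over $U_1$, it is free over $\kk[f]/(f^p)$. The second claim thus follows from the first. It also follows that the weights of $\ker f$ are $i\alpha_1+j\alpha_2$ with $0\leq i,j<p$, each with multiplicity one.

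The divided powers $f^{(r)}$ kill $\ker f$: for $0<r<p$ because $f$ does, and for $r\geq p$ by weights. So $[U,U]$ acts trivially. The socle of $\ker f$ is its zero weight space, so $\ker f$ embeds in the injective module $\kk[t_1,t_2]$. Comparing weights shows that the image is $A$.
\end{proof}

\begin{deff}
For $\mu=(x,y)$, let $t(\mu)=\lfloor(x+y)/p\rfloor$ and
\[
Y_\mu=R(A\otimes\mu),\qquad \Y_\mu=Y_\mu[-t(\mu)],\qquad Q_\mu=\St\otimes R(\mu)[-t(\mu)].
\]
\end{deff}

\begin{lem}\label{XY}
Fix $c\geq 0$.
\begin{enumerate}
\item We have $Y_{(0,b)}\cong\nabla(0,p-1)\otimes X_b$ for all $b\in\Z$.
\item If $\mu=(x,y)$ with $|x|\leq c$, then each of $R(A_1\otimes\mu)$ and $Y_\mu$ is built from $O(1)$ objects $V^{\otimes a}\otimes X_{y+O(1)}[O(1)]$ with $a=O(1)$.
\item For all $b\in\Z$, the object $X_b$ is built from $O(1)$ objects $Y_{(0,b)+O(1)}[O(1)]$.
\end{enumerate}
\end{lem}
\begin{proof}
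(1) By the tensor identity, it suffices to show that $\RInd_B^PZ'\cong\Sym^{p-1}V^*$. The weights of $Z'$ are $(i,p-1-2i)$ for $0\leq i<p$, so the left side is a module of dimension $p(p+1)/2$. Restricting polynomials to the $B$-stable line in $\PP^2$ gives a $B$-map $\Sym^{p-1}V^*\to Z'$. The adjoint $P$-map is injective, since the $P$-translates of this line cover $\PP^2$. The dimensions agree.

(2) Both objects have the form $\RInd_P^G(Z\otimes\chi^y\otimes M)$, where $M$ belongs to a finite set of complexes of $P$-modules. Each simple $P$-module is built from shifts of tilting $H$-modules, and these are summands of modules $\bar V^{\otimes a}\otimes\chi^j$. By \eqref{euler}, $M$ is therefore built from finitely many objects $V^{\otimes a}\otimes\chi^j[n]$.

(3) Let $\lambda=(p-1,b)$ and let $K$ be the complex $A_2\to A_2\otimes\alpha_2$ from \eqref{simpleperiod}, in degrees $0$ and $1$. The first coordinate of $\lambda+p\alpha_2$ is $-1$, so $\RInd_B^P(\lambda+p\alpha_2)=0$. Hence $Z\otimes\chi^b\cong\RInd_B^P(K\otimes\lambda)$. As $Z\mid Z\otimes Z^*\otimes Z$, we get $X_b\mid R(Z\otimes Z^*\otimes K\otimes\lambda)$. Now filter $Z^*$ by characters of $B$.
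\end{proof}

\begin{lem}\label{slide}
\leavevmode
\begin{enumerate}
\item Each of $\Y_\mu$ and $\Y_{\mu+p\theta}$ is built from the other and two objects $Q_{\mu+O(1)}[O(1)]$.
\item For each $c$ there is $c'$ such that $\sigma^i(\Y_{(x,y)})=0$ in both of the following cases:
\[
|x|\leq c,\ y\geq-c,\ i<-c';\qquad\qquad |y|\leq c,\ x\leq c,\ i>c'.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Lemma~\ref{thetaperiod} gives a triangle $Y_{\mu+p\theta}[-2]\to Y_\mu\to R([S\to S\otimes\theta]\otimes\mu)$. Since $R(S\otimes\nu)=\St\otimes R(\nu+(p-1)\theta)$ and $t(\mu+p\theta)=t(\mu)+2$, this proves (1).

The first case of (2) follows from Lemma~\ref{XY}(2) and Proposition~\ref{resolution}. Serre duality gives $Y_\mu^*\cong Y_{-\mu-(p+1)\theta}[3]$, so the second case follows from the first by symmetry.
\end{proof}

\section{The upper bound}\label{s:upper}

We bound $\sz(R(\mu))$ in three stages, beginning with the objects $Y_\mu$ for $\mu$ near the line $x+y=0$. Set
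\[
\kappa=2/p\quad\text{if $p$ is odd},\qquad \kappa=19/20\quad\text{if }p=2.
\]
Then $5/(3p)\leq\kappa<1$. Throughout this section, $n\geq1$.

\begin{prop}\label{centre}
If $\mu=(x,y)$ satisfies $|x+y|\leq p$ and $|\mu|\leq n$, then $\sz(Y_\mu)\leq Cn^5N(\kappa n+C)$.
\end{prop}
\begin{proof}
Call a quantity \emph{acceptable} if it satisfies a bound of this form. By symmetry we may assume that $b=y-x\geq0$, and we may assume that $b$ is large. Note that $b\leq2n$.

Every weight $\nu$ used below lies within $O(1)$ of the segment joining $(-b,0)$ to $(0,b)$. If $z(\nu)$ is the sum of its coordinates, then
\[
\|\nu\|=b+O(1),\qquad|\nu|=\tfrac12(b+|z(\nu)|)+O(1).
\]
By Lemma~\ref{amplitude}(3),
\begin{equation}\label{reach}
\sigma^i(Q_\nu)\neq0\quad\Longrightarrow\quad|pi-z(\nu)|\leq\tfrac23b+O(1).
\end{equation}
Call $\nu$ \emph{central} if $|z(\nu)|\leq\frac23b+O(1)$. Then $|\nu|\leq\frac53n+O(1)$. By Lemma~\ref{amplitude}(4), a sum of $O(n)$ sizes $\sz(Q_\nu)$ with $\nu$ central is acceptable.

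\emph{Step 1: degrees away from zero.} Subtract multiples of $p\theta$ from $\mu$ until it is within $O(1)$ of $(-b,0)$. By Lemma~\ref{slide}, there is a constant $c_0$ such that, for $i>c_0$, the module $\sigma^i(\Y_\mu)$ is a summand of a sum of modules $\sigma^{i+O(1)}(Q_\nu)$. The sum runs over a fixed list of $O(n)$ weights, all with $z(\nu)\leq O(1)$. By \eqref{reach}, only central weights contribute. So $\sum_{i>c_0}\dim\sigma^i(\Y_\mu)$ is acceptable. Moving instead towards $(0,b)$, and enlarging $c_0$ if necessary, we find that $\sum_{i<-c_0}\dim\sigma^i(\Y_\mu)$ is acceptable.

\emph{Step 2: the far end of the segment.} Let $\mu'=(0,b)+O(1)$, and move $\mu'$ in the same way to within $O(1)$ of $(-b,0)$. There is a constant $c_1$ such that, for $i>c_1$, only the objects $Q_\nu$ contribute to $\sigma^i(\Y_{\mu'})$. If $i$ is also bounded, then \eqref{reach} shows that the contributing weights are central. Hence $\dim\sigma^i(\Y_{\mu'})$ is acceptable for each fixed $i>c_1$.

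\emph{Step 3: the ends of the resolutions.} Let $b'=b+O(1)$, and write $b'=pk+r$ with $0\leq r<p$. We claim that $\dim\sigma^{-k+j}(X_{b'})$ is acceptable for each fixed $j$. These terms vanish if $j<0$ or $r=p-1$, by Proposition~\ref{resolution}. Otherwise, Lemma~\ref{XY}(3) and Step 2 prove the claim for one sufficiently large constant $j$. Corollary~\ref{window} then proves it for every fixed $j\geq0$.

\emph{Step 4: degrees near zero.} Choose $\mu^+\in\mu+p\Z\theta$ with first coordinate at most $p$ in absolute value. By Lemma~\ref{XY}(2) and Step 3, $\dim\sigma^i(\Y_{\mu^+})$ is acceptable for $|i|\leq c_0$. The object $\Y_\mu$ is built from $\Y_{\mu^+}$ and $O(n)$ objects $Q_\nu[O(1)]$. In degrees $|i|\leq c_0$, only central weights contribute, again by \eqref{reach}. Together with Step 1, this proves the proposition.
\end{proof}

\begin{prop}\label{oneroot}
If $|\mu|\leq n$ and $j\in\{1,2\}$, then $\sz(R(A_j\otimes\mu))\leq Cn^6N(\kappa n+C)$.
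\end{prop}
\begin{proof}
By symmetry, take $j=1$. Write $\mu=(x,y)$. Serre duality replaces $\mu$ by $-\mu+O(1)$, so we may assume that $x\geq-O(1)$. In the rest of the proof, weights, shifts and inequalities are understood up to errors $O(1)$.

By \eqref{simpleperiod}, $R(A_1\otimes\nu)$ is built from $R(A_1\otimes(\nu+p\alpha_2))[-2]$, $Y_\nu$ and $Y_{\nu+\alpha_2}[-1]$. Repeat this until the first coordinate is bounded, and then apply parts (2) and (3) of Lemma~\ref{XY}. We find that $R(A_1\otimes\mu)$ is built from $O(n)$ objects
\[
V^{\otimes a}\otimes Y_{\mu'}[-2s/p],\qquad \mu'=\mu+s\alpha_2,\quad 0\leq s\leq x,\quad a=O(1).
\]
Next use Lemma~\ref{slide}(1) to move each $\mu'$ parallel to $\theta$ until it reaches a weight $\mu^0$ whose coordinates have sum at most $p$ in absolute value. This builds $Y_{\mu'}[-2s/p]$ from a shift of $Y_{\mu^0}$ and $O(n)$ objects
\begin{equation}\label{pieces}
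\St\otimes R(\mu'')[-2(s-u)/p],\qquad\mu''=\mu'-u\theta,\quad u=\tfrac{\tau}{2}(x+y+s),\quad0\leq\tau\leq1.
\end{equation}
Checking the endpoints $s=0$ and $s=x$ gives $|\mu'|\leq2n$ and $|\mu^0|=\frac12|y-x+3s|\leq n$. By Proposition~\ref{centre}, the objects $Y_{\mu^0}$ contribute at most the required amount. There are $O(n^2)$ objects \eqref{pieces}, and Lemma~\ref{amplitude}(4) bounds the size of each by $Cn^4N(|\mu''|/p+C)$. Since $\mu''=(1-\tau)\mu'+\tau\mu^0$, we have $|\mu''|\leq2n$. This completes the proof for odd $p$.

Let $p=2$. It suffices to show that, for large $n$, the objects \eqref{pieces} with $|\mu''|>\frac{19}{10}n$ contribute nothing. For such an object, convexity gives $\tau<\frac1{10}$ and $|\mu'|>\frac{19}{10}n$. The first coordinate of $\mu'$ lies in $[0,n]$ and the second is at least $-n$. Hence $|\mu'|=x+y+s$ and $\mu'$ is dominant. As $x+y\leq n$ and $s\leq x\leq n$, we obtain
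\[
s>\tfrac9{10}n,\qquad y>-\tfrac1{10}n,\qquad u<\tfrac1{10}n.
\]
Moreover $\|\mu''\|\leq2n$, since this holds for $\mu'$ and $\mu^0$. By Lemma~\ref{amplitude}(3), the minimal complex of this object lies in degrees at least $\frac45n-\frac23n=\frac2{15}n$. But $A_1$ is filtered by $p$ fixed characters, so Lemma~\ref{amplitude}(2) shows that $\sigma^i(R(A_1\otimes\mu))=0$ for $i>\frac1{15}n$. The two ranges are disjoint.
\end{proof}

\begin{theo}\label{upper}
As $n\to\infty$,
\[
\log N(n)\leq\Big(\frac{5}{\log(1/\kappa)}+o(1)\Big)(\log n)^2.
\]
\end{theo}
\begin{proof}
Let $|\mu|\leq n$. Join $\mu$ to a bounded weight by $O(n)$ steps $\pm p\alpha_1,\pm p\alpha_2$, staying within $O(1)$ of the segment from $\mu$ to $0$. By \eqref{simpleperiod} and Proposition~\ref{oneroot}, each step changes $\sz(R(\cdot))$ by at most $Cn^6N(\kappa n+C)$. Hence $\sz(R(\mu))\leq Cn^7N(\kappa n+C)$.

If $|\nu|\leq n$, then $L(\nu)=R(L(\nu)|_B)$ is built from the objects $R(\mu)$, where $\mu$ runs over its $O(n^3)$ weights counted with multiplicity. Therefore
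\[
N(n)\leq Cn^{10}N(\kappa n+C).
\]
The argument of $N$ becomes bounded after $\log n/\log(1/\kappa)+O(1)$ iterations. The $i$th iteration contributes $10\log(\kappa^in)+O(1)$ to the logarithm, and summing gives the result.
\end{proof}

\section{The lower bound}\label{s:lower}

\subsection{Changing scale}
The following inequality bounds a single tilting module from below by a sum of many terms whose weights are about $p$ times smaller.

\begin{prop}\label{scale}
Let $k=2m$ be sufficiently large and let $n=pm+p-1$. Then
\[
p^{14}\dim T(n,0)\geq\sum_{j=0}^{k-1}\dim\sigma^{k+1-2j}(R(j-k,j)).
\]
\end{prop}
\begin{proof}
Let $\K$ be the complex of $B$-modules with terms
\[
\K^{2j}=S\otimes(p(j-k),pj),\qquad\K^{2j+1}=\K^{2j}\otimes\theta\qquad(0\leq j<k),
\]
and with differentials $f$ and $f^{p-1}$ alternately. By Lemma~\ref{thetaperiod}, its only cohomology is $A\otimes(-pk,0)$ in degree $0$ and $A\otimes(0,pk)$ in degree $2k-1$. So $F=R(\K)$ is built from $Y_{(-pk,0)}$ and $Y_{(0,pk)}[1-2k]$.

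By \eqref{Xdual}, $X_{-pk}=X_{p(k-2)+p-2}^*[-2]$, which has no terms above degree $k$ by Proposition~\ref{resolution}. Lemma~\ref{XY}(1) and symmetry then give $\sigma^{k+1}(Y_{(-pk,0)})=0$. Consequently
\[
\sigma^{k+1}(F)\mid\sigma^{2-k}(Y_{(0,pk)})\mid\nabla(0,p-1)\otimes\sigma^{2-k}(X_{pk}).
\]
Corollary~\ref{window} and Proposition~\ref{identify} now yield $\dim\sigma^{k+1}(F)\leq p^{14}\dim T(n,0)$.

On the other hand, $F$ is built from shifts of objects $\St\otimes R(\nu)$, so all its terms $\sigma^i(F)$ lie in $\I$. Modules in $\I$ are $G_1$-injective, and by (T2) their $G_1$-invariants are twists of tilting modules. Thus $F'=\RHom_{G_1}(\kk,F)^{[-1]}$ is represented by the tilting complex with terms $(\sigma^i(F)^{G_1})^{[-1]}$. In particular,
\[
\dim\sigma^{k+1}(F')\leq\dim\sigma^{k+1}(F).
\]

It remains to compute $F'$. There is an isomorphism of functors $(\operatorname{Ind}_B^GM)^{G_1}\cong\operatorname{Ind}_{B/B_1}^{G/G_1}(M^{B_1})$, and it passes to derived functors since all the functors involved preserve injectives \cite[I.6.12, II.12.2]{Jantzen}. The terms of $\K$ are $B_1$-injective, so $F'=R((\K^{B_1})^{[-1]})$. The $U_1$-invariants of $S$ form its zero weight space. Hence $(S\otimes\nu)^{B_1}$ is the character $\nu$ if $p$ divides $\nu$, and is zero otherwise. The odd terms of $\K^{B_1}$ therefore vanish, so its differential is zero, and
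\[
F'\cong\bigoplus_{j=0}^{k-1}R(j-k,j)[-2j].\qedhere
\]
\end{proof}

\subsection{Detecting wall weights}
We now show that a positive proportion of the terms in Proposition~\ref{scale} contain a large tilting module with a wall weight.

\begin{lem}\label{detect}
Let $a,j\geq1$, and put $e=a-j$ and $k=a+j$. Suppose that $1\leq e\leq\lfloor(a-2)/p\rfloor$ and $p\nmid a-1$. Then $\sigma^{1+e}(R(-a,j))$ has a summand $T(\mu)$, where $\mu$ is a wall weight and
\[
|\mu|\geq\tfrac12\big(k-3p(e+1)\big).
\]
\end{lem}
\begin{proof}
By \eqref{incidence}, $R(-a,j)$ is the complex
\[
(\Sym^{a-2}V)^*\otimes\Sym^{j-1}V^*\xrightarrow{\ q\ }(\Sym^{a-3}V)^*\otimes\Sym^jV^*
\]
in degrees $1$ and $2$. Over $H$ we have $V=\bar V\oplus\chi^{-1}$. So each term is a direct sum of blocks $\Delta_H(r)\otimes\nabla_H(s)$, with $r\leq a-2$, $s\leq j-1$ in the source and $r\leq a-3$, $s\leq j$ in the target. In both terms the block $(r,s)$ has level $2(k-3)-3(r+s)$.

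Write $q=q_0+q_1$, according to the summands $\chi^{-1}$ and $\bar V$. The map $q_0$ sends the block $(r,s)$ isomorphically onto the block $(r,s)$ when $r\leq a-3$. The map $q_1$ sends $(r,s)$ to $(r-1,s+1)$. The component of $q$ between the sums of the blocks with $r\leq a-3$ and $s\leq j-1$ is thus triangular and invertible, and we may cancel it. What remains in level $d=2k-3a-3s$, for $0\leq s\leq j-1$, is a complex
\[
\Delta_H(a-2)\otimes\nabla_H(s)\longrightarrow\Delta_H(r)\otimes\nabla_H(j),\qquad r=e-2+s,
\]
in degrees $1$ and $2$. The target is zero if $r<0$. Call the source $M$ and the target $M'$. Then $M[-1]$ is built from this complex and $M'[-1]$.

Choose $s=p(\lfloor(a-2)/p\rfloor-e)$. Then $0\leq s\leq a-2-pe\leq j-1$, and $r\leq j-4$. By Lemma~\ref{sl2}, $M[-1]$ has a small summand in degree $1+e$, whereas $M'[-1]$ has none above degree $1$. Hence $\sigma_H^{1+e}(R(-a,j)|_H)$ has a small summand in level $d$.

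By \eqref{restrict}, this summand occurs in some $T(\mu)\mid\sigma^{1+e}(R(-a,j))$. Then $T(\mu)\notin\I$, so $\mu$ is a wall weight. Finally, $s\geq a-1-p-pe$ and $2a=k+e$ give
\[
2|\mu|\geq-d\geq k+3e-3-3p(e+1)\geq k-3p(e+1).\qedhere
\]
\end{proof}

\begin{theo}\label{lower}
Let $g(n)$ be the minimum of $\dim T(\mu)$ over wall weights with $|\mu|\geq n$. As $n\to\infty$,
\[
\log g(n)\geq\Big(\frac1{2\log p}-o(1)\Big)(\log n)^2.
\]
\end{theo}
\begin{proof}
Let $\mu=(x,y)$ be a wall weight with $|\mu|\geq n$. By symmetry, assume that $y\leq p-2$. Apply (T1) to $T(x,y)\otimes T(0,y)$ and the Levi subgroup of $\alpha_2$. The weights in $(x,2y)-\Z\alpha_2$ form the tensor square of the simple $\SL_2$-module of dimension $y+1$. This dimension is prime to $p$, so the square has a trivial summand, which has weight $(x+y,0)$. It follows that $T(x+y,0)\mid T(x,y)\otimes T(0,y)$.

Let $n'=pm+p-1$ be the least integer of this form with $n'\geq x+y$. Then $T(n',0)$ is a summand of $T(x+y,0)\otimes V^{\otimes(n'-x-y)}$. Therefore
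\[
\dim T(n',0)\leq C\dim T(\mu).
\]

Put $k=2m$, so that $k/2\geq n/p-1$, and fix $0<\epsilon<1/(4p)$. In Proposition~\ref{scale}, write $a=k-j$ and $e=k-2j$. For large $n$, Lemma~\ref{detect} applies whenever $1\leq e\leq\epsilon k$ and $a\not\equiv1\pmod p$. There are at least $\epsilon k/5$ such values of $j$. Each contributes at least $g((1-4p\epsilon)k/2)$ to the sum.

Since $\epsilon$ is arbitrary and $g$ is nondecreasing, for every $0<\eta<1/p$ there is $c>0$ such that
\[
g(n)\geq cn\,g(\eta n)
\]
for all large $n$. Iterating gives $\log g(n)\geq(\log n)^2/(2\log(1/\eta))-O(\log n)$, with a constant depending on $\eta$. Now let $\eta$ tend to $1/p$.
\end{proof}

\section{Cell modules with three rows}\label{s:cell}

Combining \eqref{TleqN} with Theorems~\ref{upper} and~\ref{lower} proves the main result.

\begin{theo}\label{main}
Let $p$ be any prime. Put $c_p=1/(2\log p)$, and put $C_p=5/\log(p/2)$ for odd $p$ and $C_2=5/\log(20/19)$. As $n\to\infty$, the indecomposable tilting modules for $\SL_3$ satisfy
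\begin{align*}
\log\dim T(\lambda)&\leq(C_p+o(1))(\log n)^2&&\text{for all dominant $\lambda$ with }|\lambda|\leq n,\\
\log\dim T(\lambda)&\geq(c_p-o(1))(\log n)^2&&\text{for all wall weights $\lambda$ with }|\lambda|\geq n.
\end{align*}
In particular, $\dim T(n\omega_1)=\exp(\Theta((\log n)^2))$.
\end{theo}

Let $S^\mu$ and $D^\lambda$ denote the Specht and simple modules of $\kk\mathfrak S_n$, labelled as in \cite{James}, so that $D^{(n)}$ is trivial. A partition $\lambda$ with at most three rows determines the weight $(\lambda_1-\lambda_2,\lambda_2-\lambda_3)$, of norm at most $n$. If $\lambda$ and $\mu$ are two such partitions of $n$ and $\lambda$ is $p$-regular, then
\begin{equation}\label{schurweyl}
[S^\mu:D^\lambda]=(T(\lambda):\Delta(\mu))
\end{equation}
by \cite{Donkin,Erdmann}. Every composition factor of $S^\mu$ is of this form, since its label dominates $\mu$.

\begin{cor}
Let $\mu$ range over the partitions of $n$ with at most three rows. The logarithm of each of the following numbers lies between $(c_p-o(1))(\log n)^2$ and $(C_p+o(1))(\log n)^2$:
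\begin{enumerate}
\item the largest multiplicity of the trivial module in a module $S^\mu$;
\item the largest decomposition number $[S^\mu:D^\lambda]$;
\item the largest composition length of a module $S^\mu$.
\end{enumerate}
\end{cor}
\begin{proof}
The three numbers are listed in increasing order. There are $O(n^2)$ partitions of $n$ with at most three rows, and their Weyl modules have dimension $O(n^3)$. By \eqref{schurweyl}, the first number is therefore at least $\dim T(n\omega_1)/(Cn^5)$. The third is at most $Cn^2\max_{|\lambda|\leq n}\dim T(\lambda)$. Apply Theorem~\ref{main}.
\end{proof}

For $\SL_2$, write $n+1=\sum_{i\leq r}n_ip^i$ with $0\leq n_i<p$ and $n_r\neq0$. The description of tilting characters by digits \cite{STWZ} gives $\dim T(n)=2^tn_rp^r$, where $t$ is the number of nonzero digits $n_i$ with $i<r$. This is a $p$-regular sequence in the sense of \cite{AS}: it is obtained by multiplying fixed matrices indexed by the digits. Our last result shows that this feature of the Temperley--Lieb theory does not survive the passage to three rows.

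\begin{cor}
There are no complex square matrices $M_0,\dots,M_{p-1}$ and vectors $v,w$ such that, for $\SL_3$,
\[
\dim T(n\omega_1)=v^{\mathsf T}M_{n_r}\cdots M_{n_0}w
\]
for all $n\geq1$, where $n_r,\dots,n_0$ are the base-$p$ digits of $n+1$.
\end{cor}
\begin{proof}
The right side is a product of $O(\log n)$ factors of bounded norm, so it grows at most polynomially in $n$. This contradicts Theorem~\ref{main}.
\end{proof}

\end{document}
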